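\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Isoc}{Isoc}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cind}{cInd}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\DL}{\mathrm{DL}}
\newcommand{\unip}{\mathrm{unip}}
\newcommand{\AG}{\mathrm{AGCat}}
\newcommand{\one}{\mathbf 1}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
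\newcommand{\fb}{\mathfrak b}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Deligne--Lusztig sheaves and wild endoscopy]{On Deligne--Lusztig sheaves and wild endoscopy\\ for the stack of isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an unramified reductive group over a non-archimedean local field of arbitrary residue characteristic. To a character $\chi$ of an unramified maximal torus, of any depth, we attach a family of Deligne--Lusztig sheaves on the stack of $G$-isocrystals. We prove that, if the centralizer of $\chi$ in the dual group is connected, the category generated by these sheaves is equivalent to the unipotent category of the endoscopic group of $\chi$. At bad primes this group need not be a twisted Levi subgroup, or even a subgroup, of $G$. Together with Zhu's unipotent theorem, this gives a categorical local Langlands correspondence for the corresponding wildly ramified components of the stack of parameters. It also gives a Jordan decomposition for irreducible representations.
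\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an unramified connected reductive group over a non-archimedean local field $K$ of residue characteristic $p$. Lusztig \cite{Lu79} proposed to attach representations of $G(K)$ to characters $\theta$ of unramified maximal tori by carrying over the constructions of Deligne--Lusztig theory. For inner forms of $\mathrm{GL}_n$, Chan and Ivanov \cite{CI} proved that this realizes the local Langlands correspondence, if $p>n$ and $\theta$ is in general position already on the principal units. They also assembled their spaces into a family over the stack $\Isoc_G=LG/\Ad_\sigma LG$. The points of this stack are the classes $b\in B(G)$, with automorphism groups $G_b(K)$. Its category of $\ell$-adic sheaves is expected to be equivalent to the category of ind-coherent sheaves on the stack $\Loc_G$ of L-parameters, and Zhu \cite{Zhu} has proved this in depth zero.

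Over a finite field, characters in general position are only the first case of the theory. Its main result is Lusztig's Jordan decomposition \cite{Lu84}: the representations attached to an arbitrary character are classified by the unipotent representations of an endoscopic group. Our goal is to prove such a theorem over $K$, for characters of \emph{any depth}, with \emph{no condition on $p$}, and in the form of an equivalence of categories which includes the gluing between different $b$.

To state it, let $\chi$ be a geometric conjugacy class of pairs $(T,\theta)$, where $T$ is an unramified maximal torus and $\theta$ is a smooth character of $T(\cO_K)$. Equivalently, $\chi$ is a Frobenius-stable conjugacy class of homomorphisms $\hat\chi\colon I_K\to\hat T\subseteq\hat G$ with open kernel. Suppose that the centralizer $\hat H$ of $\hat\chi$ is connected. Denote by
\begin{itemize}
\item $H$ the unramified group dual to $\hat H$, and $\widetilde W_H$ its extended affine Weyl group,
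\item $\Loc_{G,\chi}$ the open and closed substack of parameters whose restriction to inertia has semisimplification $\hat\chi$,
\item $\DL_w$, for $w\in\widetilde W_H$, the Deligne--Lusztig sheaf of Section \ref{sec:trace}, whose stalk at $b$ is the cohomology of an affine Deligne--Lusztig variety of deep level with coefficients in the local system given by $\chi$,
\item $\Shv(\Isoc_G)_\chi$ the full subcategory of $\Shv(\Isoc_G,\overline{\mathbb Q}_\ell)$ generated by the $\DL_w$ under shifts and colimits,
\item $\mathscr E(G_b,\chi)$ the \emph{Lusztig series} of $\chi$, that is, the set of irreducible representations $\pi$ of $G_b(K)$ with $R\Hom(i_b^\ast\DL_w,\pi)\neq0$ for some $w$.
\end{itemize}
For $H$ and the trivial character one gets the usual affine Deligne--Lusztig sheaves $\DL_w^H$, the unipotent category $\Shv(\Isoc_H)^\unip$ and the unipotent representations.

\begin{thma}
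Let $p$ be arbitrary, and assume that $\hat H$ is connected.
\begin{itemize}
\item[(i)] There is an equivalence
\[
E\colon\Shv(\Isoc_H)^\unip\xrightarrow{\ \sim\ }\Shv(\Isoc_G)_\chi,
\]
which sends each $\DL_w^H$ to a shift of $\DL_w$.
\item[(ii)] There is an equivalence $\Shv(\Isoc_G)_\chi\cong\IndCoh(\Loc_{G,\chi})$. The subcategories attached to different classes $\chi$ are orthogonal.
\item[(iii)] There is a natural map $B(H)\to B(G)$, $b'\mapsto b$, such that $E$ takes sheaves extended by zero from $b'$ to sheaves extended by zero from $b$. For each $b$ it induces a bijection
\[
\coprod_{b'\mapsto b}\mathrm{Irr}^\unip(H_{b'}(K))\xrightarrow{\ \sim\ }\mathscr E(G_b,\chi).
\]
\end{itemize}
\end{thma}

If $H$ is an elliptic maximal torus of $G$, it follows that all $\DL_w$ vanish at the non-basic points and that the series consists of supercuspidal representations (Corollary \ref{cor:regular}). This is the analogue, for our sheaves and for all $G$ and $p$, of the vanishing conjectured in \cite[\S9]{CI}.

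For tamely ramified $\chi$, the correspondence in (ii) is due to Zhu. In positive depth, the usual approach is a reduction to depth zero on a twisted Levi subgroup. At bad primes this approach is not available. For example, let $\hat\chi$ be given by a wildly ramified character of order $p$. If $G=G_2$ and $p=3$, one can have $H=\mathrm{PGL}_3$, and if $G=\mathrm{SO}_5$ and $p=2$, one can have $H=\mathrm{PGL}_2\times\mathrm{PGL}_2$. In characteristic zero neither is a subgroup of $G$. Likewise $H$ can be of type $A_4\times A_4$ for $G=E_8$ and $p=5$. We therefore use no geometric map between $\Isoc_H$ and $\Isoc_G$. We show instead that both categories are traces of Frobenius on one monoidal category.

The proof of Theorem A has five steps:
\begin{itemize}
\item[(1)] Construct for every $p$ a family of subgroups $J_y\subseteq LG$ to which $\chi$ extends, and invertible intertwining kernels between them. See Section \ref{sec:types}.
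\item[(2)] Determine the double cosets which support $(J_y,\chi)$-equivariant sheaves. See Section \ref{sec:mackey}.
\item[(3)] Identify the resulting Hecke category, together with its Frobenius. See Section \ref{sec:hecke}.
\item[(4)] Recover $\Shv(\Isoc_G)_\chi$ from this pair. See Section \ref{sec:trace}.
\item[(5)] Compare the Newton strata and the stacks of parameters. See Section \ref{sec:LLC}.
\end{itemize}

Step (3) is the heart of the matter, and its outcome is the following.

\begin{thmb}[see Theorem \ref{thm:hecke}]
The monoidal $\infty$-category of constructible sheaves on $LG$ which are $(J_y,\chi)$-equivariant on both sides is equivalent to the Iwahori--Hecke category of $H$, compatibly with Frobenius.
\end{thmb}

In step (1) we use Roche's groups. The function defining them need not be concave at small primes, but the valuations of the structure constants make up for this. In step (2) we avoid Lie algebra arguments, which would exclude bad primes, by computing the rank of a Jacquet module. In step (3), Soergel theory determines the category only up to a $3$-cocycle on $\pi_1(H)$, and the Frobenius only up to a $2$-cocycle. Either could change the trace. We show that both vanish by a reduction to Levi subgroups of semisimple rank one.

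We do not treat disconnected centralizers. We also do not prove that $\Shv(\Isoc_G)_\chi$ is a direct factor, or that (ii) is compatible with Hecke operators; see Section \ref{sec:conj}.

\subsection*{Related work}

\subsubsection*{Deligne--Lusztig theory in positive depth}
Our sheaves are finite-level substitutes for the sheaves of \cite[\S9]{CI}, whose definition there is conditional on a sheaf formalism. The underlying varieties are affine versions of the variants of deep level Deligne--Lusztig varieties used by Chen--Stasinski \cite{CS} and Nie \cite{Nie}.

\subsubsection*{Types and reduction to depth zero}
Roche \cite{Ro} identified the Hecke algebras of principal series types with Iwahori--Hecke algebras of endoscopic groups, under assumptions which exclude the bad primes. Kamgarpour--Schedler \cite{KS} began the geometric study of these types. For a single group $G(K)$ and suitable $p$, reductions to depth zero on twisted Levi subgroups are proved in \cite{AFMO} and \cite{DF}. Dat and Fintzen point out that the categorical correspondence predicts an equivalence of the glued categories.

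\subsubsection*{Endoscopy for Hecke categories}
For tame $\chi$, endoscopic equivalences are due to Lusztig--Yun \cite{LY} in the finite case, and to Li \cite{Li} and Dhillon--Li--Yun--Zhu \cite{DLYZ} in the affine case. The coalgebra in Section \ref{sec:neutral} is taken from \cite{LY}. The passage from Hecke categories to $\Isoc_G$ by a trace is Zhu's method \cite{Zhu}. We carry it out in the formalism of Gaitsgory--Rozenblyum--Varshavsky \cite{GRV1,GRV2}, using a properness argument in the style of \cite{BGO}.

\section{Notation}\label{sec:notation}

Let $\varpi$ be a uniformizer of $K$, $\mathbb F_q$ its residue field, $K_n$ the unramified extension of degree $n$, and $\breve K$ the completed maximal unramified extension, with integers $\breve\cO$, valuation $v$ and Frobenius $\sigma$. Put $\Lambda=\overline{\mathbb Q}_\ell$ with $\ell\ne p$, and fix $q^{1/2}\in\Lambda$. All schemes are perfect schemes over $\overline{\mathbb F}_q$, and we identify subgroups of the loop group $LG$ with their points. Categories are $\infty$-categories.

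Let $T$ be a maximal torus of a reductive $\cO_K$-model of $G$, with cocharacter lattice $X_\ast$, roots $\Phi$, Weyl group $W$ and apartment $\mathscr A=X_\ast\otimes\mathbb R$. Fix a Chevalley system $(u_\alpha)$ over $\breve\cO$. For an affine root $\psi=\alpha+n$ put $U_\psi=u_\alpha(\varpi^n\breve\cO)$. The element $t_\lambda=\lambda(\varpi)^{-1}$ acts on $\mathscr A$ as translation by $\lambda$. Write $T_0=T(\breve\cO)=\bar T\times T_{0+}$, where $\bar T$ is the torus of Teichm\"uller lifts.

By a \emph{character} $\chi$ we mean a multiplicative local system of rank one and finite order on $T_0$. Its trace functions are smooth characters $\theta_n$ of $T(\cO_{K_n})$, defined for all sufficiently divisible $n$. By class field theory they correspond to a homomorphism $\hat\chi\colon I_K\to\hat T$. Let $\Phi_H$ be the set of roots $\alpha$ for which $(\alpha^\vee)^\ast\chi$ is trivial, and $W_H$ its Weyl group. The centralizer of $\hat\chi$ is connected exactly when $W_H$ is the stabilizer of $\chi$ in $W$.

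\subsection{Sheaves on the stack of isocrystals}
We use the sheaf theory $\Shv$ of \cite{Zhu}, and the following results proved there.
\begin{itemize}
\item[(Z1)] The Newton stratum $i_b$ is the pro-\'etale classifying stack of $G_b(K)$, and its sheaves form the derived category of smooth representations. The functors $i_{b!},i_{b\ast},i_b^\ast,i_b^!$ satisfy the usual gluing formalism for the partial order on $B(G)$. Basic strata are closed.
\item[(Z2)] For an unramified group $H$, the category $\Shv(\Isoc_H)^\unip$ of sheaves with unipotent stalks is generated by the $\DL_w^H$. It is equivalent to $\IndCoh(\Loc_H^\unip)$, where $\Loc_H^\unip$ classifies the parameters which are unipotent on inertia.
\end{itemize}

\subsection{Categorical representations}
We work in the symmetric monoidal $2$-category $\AG$ of \cite{GRV1}, formed with perfect schemes. An object assigns to each scheme $S$ of finite type a presentable $\Lambda$-linear category, with $!$-pullbacks, $\ast$-pushforwards and external products by sheaves. Colimits and equivalences are computed for each $S$ separately. A scheme $Y$ of finite type gives the object $D(Y)\colon S\mapsto\Shv(S\times Y)$, and $D(Y)\otimes D(Y')=D(Y\times Y')$. Ordinary presentable categories embed monoidally and fully faithfully, by tensoring with the unit $D(\mathrm{pt})$.

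For pro-schemes and ind-schemes such as $T_0$ and $LG$, define $D$ by limits and colimits along $\ast$-pushforwards. Then $\Hom(D(Y),D(\mathrm{pt}))=\Shv(Y)$. The object $A=D(LG)$ is an algebra under $\ast$-convolution, and an \emph{$LG$-module} is an $A$-module. We use the following standard facts; see \cite{GRV2} for groups of finite type, from which the other cases follow by passing to the limit.

\begin{itemize}
\item[(A1)] For a closed connected subgroup $J$ of a parahoric, with a multiplicative local system $\chi$, the invariants $\cM^{J,\chi}$ agree with the coinvariants. If $J$ is pro-unipotent, they form a full subcategory, and averaging $\Av$ is right adjoint to the inclusion. We have $\cM=\colim\cM^{J_i}$ if the $J_i$ shrink to $1$. The coinvariants for an increasing union of pro-unipotent groups $U_i$ are $\colim\cM^{U_i}$, formed along $\Av$.
\item[(A2)] If an equivariant functor has a right adjoint in $\AG$, then this adjoint is equivariant.
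\item[(A3)] Let $V$ be the $\bar T$-module of rank one given by a Kummer local system. Then the map $V\otimes_{\End V}V^\vee\to D(\bar T)$ is the inclusion of the corresponding monodromic objects, and it has a right adjoint.
\end{itemize}

Given pairs $(J,\chi)$ and $(J',\chi')$, call $g\in G(\breve K)$ \emph{relevant} if $\chi$ and ${}^g\chi'$ agree on the identity component of $J\cap gJ'g^{-1}$. Objects which are equivariant for both pairs have no stalks or costalks at irrelevant points. This holds also with a parameter scheme $S$, because two-sided averaging on a stratum of irrelevant points is given by a constructible kernel whose stalks vanish.

\section{Roche's groups in arbitrary residue characteristic}\label{sec:types}

In this section and the next, $\chi$ is any character.

\subsection{The groups $J_y$}
For $\lambda\in X_\ast$ let $r(\lambda)$ be the least integer $r\ge0$ such that $\lambda^\ast\chi$ is trivial on $1+\varpi^{r+1}\breve\cO$, and put $r_\alpha=r(\alpha^\vee)$. For $y\in\mathscr A$ let $J_y$ be the group generated by $T_0$ and the groups
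\[
U_{\alpha,y}=\{u_\alpha(a)\colon v(a)+\alpha(y)>r_\alpha/2\},\qquad\alpha\in\Phi.
\]
Define $J_y^+$ in the same way with $T_{0+}$ in place of $T_0$. For $\beta\neq\pm\alpha$ write Chevalley's formula as
$[u_\alpha(a),u_\beta(b)]=\prod_{i,j>0}u_{i\alpha+j\beta}(C_{ij}a^ib^j)$.

\begin{lm}\label{lm:comm}
If $v(a)+\alpha(y)\ge r_\alpha/2$ and $u_\beta(b)\in U_{\beta,y}$, then each factor of this commutator lies in $U_{i\alpha+j\beta,y}$.
\end{lm}

\begin{proof}
Let $\gamma=i\alpha+j\beta$ and $C=C_{ij}$. We claim that $C\gamma^\vee\in\bZ\alpha^\vee+\bZ\beta^\vee$. We have
\[
|\gamma|^2\gamma^\vee=i|\alpha|^2\alpha^\vee+j|\beta|^2\beta^\vee,
\]
so we may assume that $\gamma$ is long and $\alpha$ is short, with $|\gamma|^2=m|\alpha|^2$. If $\beta$ is long, then $i=m$. If $\beta$ is short, then $C=\pm m$, by the commutator formulas in types $B_2$ and $G_2$. This proves the claim, and hence $r(C\gamma^\vee)\le\max(r_\alpha,r_\beta)$.

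We may assume $C\ne0$ in $K$. If $p\nmid C$, then $r_\gamma=r(C\gamma^\vee)$. Otherwise $C=\pm p$, and with $e=v(p)$ the $p$-th power map is an isomorphism $1+\varpi^k\breve\cO\to1+\varpi^{k+e}\breve\cO$ for all $k>e$. Thus $r_\gamma\le\max(r(C\gamma^\vee),e)+e$. In both cases $r_\gamma\le r_\alpha+r_\beta+2v(C)$, so
\[
v(Ca^ib^j)+\gamma(y)>v(C)+(r_\alpha+r_\beta)/2\ge r_\gamma/2.\qedhere
\]
\end{proof}

For opposite roots we have
\begin{equation}\label{eq:SL2}
u_\alpha(a)u_{-\alpha}(b)=u_{-\alpha}\Big(\frac b{1+ab}\Big)\,\alpha^\vee(1+ab)\,u_\alpha\Big(\frac a{1+ab}\Big).
\end{equation}

\begin{prop}\label{prop:group}
For every positive system, $J_y=\prod_{\alpha<0}U_{\alpha,y}\cdot T_0\cdot\prod_{\alpha>0}U_{\alpha,y}$. The pullback of $\chi$ along the projection to $T_0$ is multiplicative and independent of the positive system.
\end{prop}

\begin{proof}
Work with points over $\breve K$ or over $K_n$, and let $T'=\prod_\alpha\alpha^\vee(1+\varpi^{r_\alpha+1}\cO)$, where $\cO$ is the ring of integers. By Lemma \ref{lm:comm}, the product of the $U_{\alpha,y}$ over a positive system is a group and can be taken in any order. By \eqref{eq:SL2}, the set $\prod_{\alpha<0}U_{\alpha,y}\cdot T'\cdot\prod_{\alpha>0}U_{\alpha,y}$ is unchanged when a simple root is replaced by its negative. It is therefore independent of the positive system, and so stable under left multiplication by every $U_{\alpha,y}$. Thus it is a group, normalized by $T_0$. This gives the product decomposition. As $\theta_n$ is trivial on $T'$, it extends to a character which is trivial on all $U_{\alpha,y}$. This holds for all sufficiently divisible $n$, and the assertion on local systems follows from that on trace functions.
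\end{proof}

We denote the extension again by $\chi$. The product decomposition shows that $J_y\cap J_z$ is computed root by root. In particular it is connected, and the two extensions agree on it.

\subsection{Adjacent chambers}
A \emph{wall} is a hyperplane $\{\psi=r_\alpha/2\}$, where $\psi$ is an affine root with gradient $\alpha$. It is an \emph{$H$-wall} if $\alpha\in\Phi_H$, in which case $r_\alpha=0$. The walls cut $\mathscr A$ into \emph{chambers}, on each of which $J_y$ is constant. From now on $y,y',z$ denote points of chambers which lie on no root hyperplane.

Let $y,y'$ be separated by a single wall $\{\psi=r_\alpha/2\}$, with $\psi(y)>r_\alpha/2$. Put $\psi'=r_\alpha-\psi$, let $y_0$ be a general point of the common face, and let $\widetilde J$ be generated by $J_y=U_\psi J_{y_0}$ and $J_{y'}=U_{\psi'}J_{y_0}$.

\begin{lm}\label{lm:wall}
The group $\widetilde J$ normalizes $J_{y_0}^+$ and fixes the restriction of $\chi$ to it. Moreover:
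\begin{itemize}
\item[(i)] If $r_\alpha>0$, each $u\in U_{\psi'}\smallsetminus J_{y_0}$ normalizes $J_y^+$ and changes $\chi$ on $U_\psi$.
\item[(ii)] If $r_\alpha=0$, then $\widetilde J/J_{y_0}^+$ is reductive of semisimple rank one, and $J_y,J_{y'}$ give opposite Borel subgroups. The restriction of $\chi$ to $J_y^+$ extends to a multiplicative local system on $\widetilde J$, trivial on $\bar T$ and on the root groups.
\end{itemize}
\end{lm}

\begin{proof}
By Lemma \ref{lm:comm} and \eqref{eq:SL2}, $J_{y_0}^+$ is normal in $J_y$ and in $J_{y'}$, and $\chi$ is multiplicative on both. In case (i), conjugating $u_\alpha(a)$ by $u=u_{-\alpha}(b)$ introduces the torus component $\alpha^\vee(1\pm ab)$. Here $1\pm ab$ runs through $1+\varpi^{r_\alpha}\breve\cO$, where $(\alpha^\vee)^\ast\chi$ is non-trivial.

In case (ii), $\widetilde J$ is the product of $J_{y_0}^+$ and the parahoric at $y_0$ of the Levi subgroup with roots $\pm\alpha$. Over $K_n$, the character which is $\theta_n$ on $T_{0+}$ and trivial on $\bar T$ kills $\alpha^\vee(\cO_{K_n}^\times)$. So it extends to this parahoric, trivially on the image of $\mathrm{SL}_2$, and then to $\widetilde J$. The extension is the trace function of a local system on the open subset $J_yJ_{y'}$, hence on all its translates, hence on $\widetilde J$.
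\end{proof}

\subsection{Intertwining kernels}
Let $\cH_{y,z}$ be the category of constructible complexes on $LG$ with bounded support which are $(J_y,\chi)$-equivariant on the left and $(J_z,\chi)$-equivariant on the right. These categories are composed by $\ast$-convolution, and an object of $\cH_{y,z}$ defines a functor $\cM^{J_z,\chi}\to\cM^{J_y,\chi}$ for every $LG$-module $\cM$. Let $\nabla_{y,z}$ be the $\ast$-extension of the equivariant local system of rank one on $J_yJ_z$, shifted to be perverse on $LG/J_z$. Up to this shift, it acts by averaging.

\begin{lm}\label{lm:kernels}
Let $y,y'$ be separated by a single wall.
\begin{itemize}
\item[(i)] The kernel $\nabla_{y',y}$ is invertible. If the wall is not an $H$-wall, its inverse is $\nabla_{y,y'}$.
\item[(ii)] We have $\nabla_{y',y}\ast\nabla_{y,z}\cong\nabla_{y',z}$ if $z$ lies on the same side as $y$, and also if the wall is not an $H$-wall. The same holds for convolution on the right.
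\end{itemize}
\end{lm}

\begin{proof}
(i) If $r_\alpha>0$, then $\nabla_{y,y'}\ast\nabla_{y',y}$ is a $\ast$-pushforward from $J_yU_{\psi'}J_y$. By Lemma \ref{lm:wall}(i), the points of this set outside $J_y$ are irrelevant. The costalk on $J_y$ is $R\Gamma(\mathbb A^1,\Lambda)=\Lambda$, so the product is the unit. If $r_\alpha=0$, Lemma \ref{lm:wall}(ii) reduces us to Kummer local systems on a reductive group of semisimple rank one, where the claim is standard \cite[\S3]{LY}.

(ii) If $z$ is on the side of $y$, then $U_\psi\subseteq J_z$ and $J_{y'}\cap J_z=J_{y_0}\cap J_z$. Thus multiplication is an isomorphism $J_{y'}J_y\times^{J_y}J_yJ_z\to J_{y'}J_z$. Otherwise this argument gives $\nabla_{y,z}\cong\nabla_{y,y'}\ast\nabla_{y',z}$, and we apply (i).
\end{proof}

\subsection{Jacquet functors}
Let $P=MU$ be a parabolic subgroup of $G_{\breve K}$ with $T\subseteq M$. Then $J_y^M=J_y\cap LM$ is the group attached to $(M,\chi,y)$.

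\begin{lm}\label{lm:jacquet}
For each $LG$-module $\cM$, the projection $\cM^{J_y,\chi}\to(\cM_{LU})^{J_y^M,\chi}$ is an equivalence. For $n$ sufficiently divisible, the analogous map for a smooth representation of $G(K_n)$ is bijective.
\end{lm}

\begin{proof}
Move $y$ along a ray which is central in $M$ and on which the roots of $U$ increase. We may assume that it crosses one wall at a time, and we pick points $y=y_1,y_2,\dots$ in the successive chambers. Write $J_{y_i}=U_iJ_y^MU_i^-$. The $U_i$ exhaust $LU$, and the $U_i^-$ shrink to $1$. By (A1),
\[
(\cM_{LU})^{J_y^M,\chi}=\colim_i\cM^{U_iJ_y^M,\chi}=\colim_{i\le j}\cM^{J_{y_i}\cap J_{y_j},\chi},
\]
with averaging in $i$ and inclusions in $j$. The diagonal is cofinal, and its transition functors are equivalences by Lemma \ref{lm:kernels}(i). Taking Frobenius traces in that lemma shows that averaging is also bijective for representations, and the same argument applies.
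\end{proof}

Since the Hecke category of $M$ acts on the right hand side, we get a monoidal functor $\Phi_P$ from it to the Hecke category of $G$, a priori without the constructibility conditions. These functors are transitive in $P$. We will use the following observation.

\begin{rem}\label{rem:transition}
The projection in Lemma \ref{lm:jacquet} commutes with averaging across any wall at which $J_y\cap LU$ grows. So if $y$ and $z$ lie in one chamber for $M$, the resulting equivalence $\cM^{J_z,\chi}\cong\cM^{J_y,\chi}$ is a composite of such averaging functors and their inverses.
\end{rem}

\section{A Mackey formula}\label{sec:mackey}

\begin{thm}\label{thm:mackey}
Let $\chi,\chi'$ be characters, $J=J_y$ a group attached to $\chi$, and $J'=J'_z$ a group attached to $\chi'$. The relevant elements for $(J,\chi)$ and $(J',\chi')$ are those of the double cosets $J\dot wJ'$, where $w\in X_\ast\rtimes W$ and $w\chi'=\chi$.
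\end{thm}

\begin{proof}
These cosets are relevant, as $\dot wJ'\dot w^{-1}=J_{wz}$. Conversely, let $g$ be relevant. We may assume $g\in G(K_n)$. The quotient of $\theta_n$ and ${}^g\theta_n'$ factors through the component group of $J\cap gJ'g^{-1}$, and replacing $n$ by $nm$ raises it to the $m$-th power. So, for suitable $n$, the element $g$ intertwines $\theta=\theta_n$ and $\theta'=\theta'_n$. In the rest of the proof all groups are groups of $K_n$-points.

Let $V=\cind_{J'}^G\theta'$, and let $B=TU$ and $TU^-$ be opposite Borel subgroups. By Lemma \ref{lm:jacquet}, $V$ corepresents $\pi\mapsto(\pi_{U^-})^{T_0,\theta'}$. By Bernstein's second adjointness \cite{Be}, $V$ is therefore parabolically induced from $\cind_{T_0}^T\theta'$. The geometric lemma \cite{BZ} shows that $(V_U)^{T_0,\theta}$ is a free $\Lambda[X_\ast]$-module of rank
\[
N=\#\{w\in W\colon w\chi'=\chi\}.
\]
By Lemma \ref{lm:jacquet} again, this module is isomorphic to $V^{J_y,\theta}$ for every $y$.

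The space $V^{J_y,\theta}$ has a basis indexed by the intertwining double cosets. Write it as $V_{0,y}\oplus V_{1,y}$, where $V_{0,y}$ is spanned by the cosets in the theorem and $V_{1,y}$ by the others. If $e_y$ is the idempotent of $(J_y,\theta)$, then $V_{0,y}$ is spanned by the functions $e_ye_{wz}\dot w$.

We claim that for adjacent $y,y'$ the operator $e_{y'}$ maps $V_{0,y}$ to $V_{0,y'}$. By Lemma \ref{lm:kernels}(ii) we may assume that the wall is an $H$-wall, with reflection $s$, and that $wz$ is on the side of $y'$. Then $e_{y'}e_ye_{wz}=e_{y'}e_ye_{y'}e_{wz}$. The element $e_{y'}e_ye_{y'}$ is a linear combination of $e_{y'}$ and $e_{y'}\dot se_{y'}$, and
\[
e_{y'}\dot se_{y'}e_{wz}=e_{y'}e_ye_{swz}\dot s=e_{y'}e_{swz}\dot s.
\]
This proves the claim. Identify $\Lambda$ with $\mathbb C$. The adjoint operator $e_y$ maps $V_{0,y'}$ to $V_{0,y}$, so $e_{y'}$ also maps $V_{1,y}$ to $V_{1,y'}$. By Remark \ref{rem:transition}, the images $V_0,V_1$ of the two summands in $(V_U)^{T_0,\theta}$ do not depend on $y$. As $t_\lambda V_{i,y}=V_{i,y+\lambda}$, they are $\Lambda[X_\ast]$-submodules.

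For $w\in W$ with $w\chi'=\chi$, the function supported on $\dot wJ'$ lies in $V_{0,wz}$. Its image in $V_U$ is non-zero, because $\theta'$ is trivial on the root groups. The double cosets $Ut_\lambda\dot wJ'$ are pairwise distinct, since $J'$ lies in an Iwahori subgroup. Hence $V_0$ has rank at least $N$. So $V_1$ is a submodule of rank zero in a free module, and it vanishes.
\end{proof}

Let $I$ be the Iwahori subgroup attached to $y$, and $I^+$ its pro-unipotent radical.

\begin{cor}\label{cor:mackey}
An element of $I^+$ which is relevant for $(J_y^+,\chi)$ on both sides lies in $J_y^+$.
\end{cor}

\begin{proof}
Over a suitable $K_n$ it intertwines $\theta_n|_{J_y^+}$, and hence two extensions of this character to $J_y$. These have the same numbers $r_\alpha$ as $\chi$. By the proof of Theorem \ref{thm:mackey}, the element lies in some $J_y\dot wJ_y$. The Bruhat decomposition forces $w=1$, and $J_y\cap I^+=J_y^+$.
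\end{proof}

\section{The Hecke category}\label{sec:hecke}

From now on, the $W$-orbit of $\chi$ is $\sigma$-stable and $W_H$ is the stabilizer of $\chi$. Twisting $T$ by an element of $W$, we may assume that $\sigma$ fixes $\chi$ and a positive system $\Phi_H^+$. Then $H$ is the unramified group with maximal torus $T$ and positive roots $\Phi_H^+$.

Let $\mathbf a\subseteq\mathscr A$ be the fundamental alcove of $H$, and $S$ the set of reflections in its walls. We have $\widetilde W_H=X_\ast\rtimes W_H=W^\circ\rtimes\Omega$, where $W^\circ=\langle S\rangle$ and $\Omega\cong X_\ast/\bZ\Phi_H^\vee$. We write $\ell$ for the length function of $\widetilde W_H$.

Fix $y\in\mathbf a$ and put $\cH=\cH_{y,y}$, with unit $\one$. By Lemma \ref{lm:kernels}, conjugation by $\nabla_{z,y}$ identifies $\cH$ with $\cH_{z,z}$ for each $z\in\mathbf a$. Taking $z=\sigma(y)$, we obtain a monoidal automorphism $\sigma$ of $\cH$. For $w\in\widetilde W_H$ let $\nabla_w=\nabla_{y,wy}\ast\delta_{\dot w}$. Put
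\[
R=\End^\bullet(\one)=\mathrm{Sym}(X^\ast(T)\otimes\Lambda),
\]
with $X^\ast(T)$ in degree $2$. The same definitions for $H$ and the trivial character give the Iwahori--Hecke category $\cH_H$.

\begin{thm}\label{thm:hecke}
There is a $\sigma$-equivariant monoidal equivalence $\cH_H\cong\cH$ which is the identity on $R$ and sends $\nabla_w$ to $\nabla_w$.
\end{thm}

\begin{rem}
We will describe $(\cH,\sigma)$ in terms of the root datum of $H$ with its Frobenius. The description applies equally to $\cH_H$, which gives the theorem. Section \ref{sec:neutral} treats $W^\circ$ and Section \ref{sec:omega} treats $\Omega$, both on the level of cohomology. Section \ref{sec:formal} supplies the higher homotopies.
\end{rem}

\subsection{General preparations}
Let $\Delta_w$ and $\mathrm{IC}_w$ be the $!$-extension and the intermediate extension corresponding to $\nabla_w$. By Theorem \ref{thm:mackey}, each of the three families generates $\cH$, and $\Hom^\bullet(\Delta_w,\nabla_x)$ is $R$ for $w=x$ and zero otherwise. Changing $y$ inside $\mathbf a$ preserves the $\nabla_w$, hence the perverse $t$-structure, the $\Delta_w$ and the $\mathrm{IC}_w$. By Lemma \ref{lm:kernels}, the $\nabla_w$ are invertible, and $\nabla_w\ast\nabla_x\cong\nabla_{wx}$ if the lengths add. For $\omega\in\Omega$, convolution with $\nabla_\omega$ permutes the $\nabla_w$, so $\nabla_\omega=\mathrm{IC}_\omega=\Delta_\omega$.

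Let $s\in S$, and move $y$ next to the wall of $s$. Then $\chi$ extends to the group $\widetilde J$ of Lemma \ref{lm:wall}, and this local system is $C_s=\mathrm{IC}_s[-1]$. It comes with a restriction map $\epsilon_s\colon C_s\to\one$, and there are triangles
\begin{equation}\label{eq:triangles}
\Delta_s[-1]\to C_s\to\one,\qquad\one[-2]\to C_s\to\nabla_s[-1].
\end{equation}
We have $\cF\ast C_s=\pi_s^\ast\pi_{s\ast}\cF$ for the $\mathbb P^1$-bundle $\pi_s\colon LG/J_y\to LG/\widetilde J$. If $ws>w$, the orbits of $w$ and $ws$ are a section and its complement over a single orbit. So $\Delta_w\ast C_s$ is an extension of $\Delta_w$ by $\Delta_{ws}[-1]$, and $\Delta_{ws}\ast C_s\cong\Delta_w\ast C_s[-1]$. The dual statements hold for the $\nabla_w$.

These are the same recursions as in $\cH_H$. Consequently, for a word $\underline w=(s_1,\dots,s_k)$, the product $C_{\underline w}=C_{s_1}\ast\dots\ast C_{s_k}$ is filtered by even shifts of the $\Delta_x[-\ell(x)]$, and also of the $\nabla_x[-\ell(x)]$, with the usual multiplicities. It follows that $\Hom^\bullet(C_{\underline w},C_{\underline x})$ is even and free over $R$, with graded rank given by Soergel's Hom formula. It also follows by induction that the $\Delta_x$, the $\nabla_x$ and the $\mathrm{IC}_x$ with $x\le w$ generate the same subcategory.

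\subsection{The neutral block}\label{sec:neutral}
Let $\cD$ be the diagrammatic category of $(W^\circ,S)$ for its action on $X_\ast\otimes\Lambda$. We recall the following from \cite{EW}. It is the graded monoidal category with objects the products of generators $\mathsf B_s$. Its morphisms are generated by $R$, two dots and two trivalent vertices for each $s$, and a vertex for each ordered pair $s,t$ generating a finite group. Each defining relation involves only a subset $S'\subseteq S$ generating a finite group. For such $S'$ the category $\cD_{S'}$ is that of Bott--Samelson bimodules. The morphism spaces of $\cD$ are free over $R$, with graded rank given by the Hom formula. After inverting the roots, its Karoubi envelope is semisimple with invertible simple objects.

\begin{prop}\label{prop:neutral}
There is a unique graded monoidal functor from $\cD$ to the graded homotopy category of $\cH$ which is the identity on $R$, sends $\mathsf B_s$ to $C_s[1]$, and sends the dot $\mathsf B_s\to\one$ to $\epsilon_s$. It is fully faithful.
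\end{prop}

\begin{proof}
By the Hom formula, the image of each remaining generator lies in a space of dimension one. The scalars are fixed by the barbell relation, the unit relations and the relation for a dot on a two-colour vertex. This proves uniqueness, also for each $\cD_{S'}$. So it is enough to construct the functor on $\cD_{S'}$, for $W'=\langle S'\rangle$ finite.

Let $w'$ be the longest element of $W'$ and $\Theta=\mathrm{IC}_{w'}[-\ell(w')]$. It is a pullback along $\pi_s$ for each $s\in S'$. Therefore it is filtered by the $\Delta_x[-\ell(x)]$, $x\in W'$, each occurring once, with last quotient $\epsilon\colon\Theta\to\one$. Moreover $\Theta\ast C_s\cong\Theta\oplus\Theta[-2]$, so that $\Theta\ast\Delta_x\cong\Theta[-\ell(x)]$. Hence the fibre of $\mathrm{id}\ast\epsilon\colon\Theta\ast\Theta\to\Theta$ is filtered by objects $\Theta[-2j]$ with $j>0$. As $\Theta$ has no negative self-extensions, there is a unique map $\Theta\to\Theta\ast\Theta$ compatible with the maps to $\one$. The same uniqueness for three factors shows that $\Theta$ is a coalgebra.

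Thus $\bV=\Hom^\bullet(\Theta,-)$ is a lax monoidal functor to graded $R$-bimodules, with $\bV(\one)=R$. The projective bundle formula for $\pi_s$ gives
\[
\bV(\cF\ast C_s)=\bV(\cF)\otimes_{R^s}R.
\]
The image of $\bV(\cF)\otimes_R\bV(C_s)$ in this module contains $\bV(\cF)\otimes1$. By comparing dimensions we see that $\bV$ is monoidal on the objects $C_{\underline w}$ with letters in $S'$, and that it sends them to Bott--Samelson bimodules.

The cone of $\Delta_s\to\nabla_s$ is the cone of a root acting on $\one$. So after inverting the roots, the category generated by these objects is semisimple, with simple objects $\nabla_x$, $x\in W'$. As $\bV(\nabla_x)$ is free of rank one, $\bV$ is faithful on the $C_{\underline w}$. By the Hom formula it is fully faithful, and its inverse is the required functor on $\cD_{S'}$.

The resulting functor on $\cD$ is faithful after inverting the roots, since invertible objects have non-zero images. So it is faithful, and then full by the Hom formula.
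\end{proof}

By uniqueness, conjugation by $\nabla_\omega$ acts on $\cD$ through the action of $\omega$ on $S$ and $R$. Likewise, $\sigma$ acts on $\Hom^{2i}(C_{\underline w},C_{\underline x})$ as $q^{-i}$ times the map induced by the automorphism of the root datum of $H$.

\subsection{Elements of length zero}\label{sec:omega}
The objects isomorphic to some $\nabla_\omega$ form a monoidal groupoid $\widetilde\Omega$, with $\pi_0=\Omega$ and automorphism groups $\Lambda^\times$.

\begin{prop}\label{prop:omega}
The projection $\widetilde\Omega\to\Omega$ has a $\sigma$-equivariant monoidal section.
\end{prop}

Let $\overline\cH$ be the quotient of $\cH$ by the thick two-sided ideal generated by the $C_s$. This ideal consists of the objects whose perverse constituents are $\mathrm{IC}_w$ with $\ell(w)>0$. Indeed, the constituents of $\cF\ast C_s$ are pullbacks along $\pi_s$, and $\mathrm{IC}_w$ is a summand of $\mathrm{IC}_w\ast C_s$ if $ws<w$. Hence the $t$-structure descends, and $\widetilde\Omega$ embeds fully faithfully into the groupoid of invertible objects of the homotopy category of $\overline\cH$. By \eqref{eq:triangles}, $\nabla_s\cong\one$ in $\overline\cH$.

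Let $B\supseteq T$ be a Borel subgroup of $G_{\breve K}$ whose roots contain $\Phi_H^+$. Write $\Phi_B(\lambda)=\Phi_B(\delta_{t_\lambda})$. By Remark \ref{rem:transition} and Lemma \ref{lm:kernels}, this is a shift of a product of objects $\nabla_s^{\pm1}$ and of $\nabla_\omega$, where $\omega$ is the class of $\lambda$. Its image in $\overline\cH$ is a shift of $\nabla_\omega$, and the shift is additive in $\lambda$. Removing it by means of the monoidal functor $n\mapsto\Lambda[n]$, we get a monoidal functor
\[
\cW_B\colon X_\ast\to\widetilde\Omega.
\]
For $\mu\in\bZ\Phi_H^\vee$ the object $\cW_B(\mu)$ is isomorphic to $\one$. So the isomorphism $\cW_B(\lambda)\ast\cW_B(\mu)\cong\cW_B(\mu)\ast\cW_B(\lambda)$ is a scalar $c(\lambda,\mu)$, which is multiplicative in both variables.

\begin{lm}\label{lm:wakimoto}
Up to monoidal isomorphism, $\cW_B$ does not depend on $B$. Moreover $c=1$.
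\end{lm}

We first deduce the proposition. Recall that for an abelian group $Y$, the commutator identifies $H^2(Y,\Lambda^\times)$ with the group of alternating forms on $Y$.

\begin{proof}[Proof of Proposition \ref{prop:omega}]
Since $c=1$, the restriction of $\cW_B$ to $\bZ\Phi_H^\vee$ has a monoidal trivialization, and this trivialization is invariant under conjugation by $X_\ast$. So $\cW_B$ descends to a section over $\Omega$. This section differs from its $\sigma$-conjugate by an alternating form on $\Omega$. The pullback of the form to $X_\ast$ is the difference between $\cW_B$ and $\cW_{\sigma(B)}$, which is trivial. So the form is trivial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:wakimoto}]
Let $\alpha$ be a simple root of $B$, let $P\supseteq B$ be the corresponding parabolic with Levi subgroup $M$, and let $\cH^M$ be the Hecke category of $M$. Then $\Phi_B=\Phi_P\circ\Phi^M_{B\cap M}$. Put $X_0=\ker(\alpha\colon X_\ast\to\bZ)$.

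Call a monoidal functor $\Psi$ from $X_\ast$ to $\cH^M$ or $\overline{\cH^M}$ \emph{central} if for $\zeta\in X_0$ we have $\Psi(\zeta)=\delta_{t_\zeta}$, and the commutation of $\Psi(\zeta)$ with each $\Psi(\lambda)$ is the one given by the centrality of $t_\zeta$ in $LM$. By construction $\Phi^M_{B\cap M}$ is central. Two central functors with isomorphic values are monoidally isomorphic. Indeed, they differ by an alternating form which vanishes on $X_0\times X_\ast$, and $X_\ast/X_0$ is cyclic. If the values agree up to shift, the same holds after twisting by a shift which factors through $X_\ast/X_0$. Note that twisting by the shift $d\colon X_\ast\to\bZ$ changes commutation isomorphisms by $(-1)^{d(\lambda)d(\mu)}$.

First let $\alpha\notin\Phi_H$ and $B'=s_\alpha(B)$. For a wall in direction $\alpha$, averaging is $\nabla[-1]$, and the inverse of the opposite averaging is $\nabla[1]$. So $\Phi^M_{B\cap M}(\lambda)$ and $\Phi^M_{B'\cap M}(\lambda)$ differ by an even shift, and $\cW_B\cong\cW_{B'}$. Any two of our Borel subgroups are joined by such steps. This proves the first assertion.

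Now let $\alpha$ be a simple root of $\Phi_H^+$. We may choose $B$ so that $\alpha$ is simple for $B$. The functor $\Phi_P$ induces a functor $\overline{\cH^M}\to\overline\cH$. To see this, let $t$ be one of the two simple affine reflections of $M$, and move $y$, inside its alcove for $M$, next to the wall of $t$. There the parahoric of $M$ attached to $t$ normalizes $J_y\cap LU$ and $J_y\cap LU^-$ by Lemma \ref{lm:comm}. So $\Phi_P$ sends $C_t$ to the local system on $\widetilde J$. By Remark \ref{rem:transition}, at the original point $y$ the object $\Phi_P(C_t)$ is conjugate to some $C_s$ by an invertible object.

Next, there is a homomorphism $\rho$ from $X_\ast$ to the normalizer of $(J_y^M,\chi)$ in $LM$, with $\rho(\zeta)=t_\zeta$ on $X_0$ and $\rho(\alpha^\vee)=1$, such that $\rho(\lambda)$ lies in the component of $t_\lambda$. If $\alpha(X_\ast)=2\bZ$ this is clear, as $X_\ast=X_0\oplus\bZ\alpha^\vee$. Otherwise choose $\lambda_0$ with $\alpha(\lambda_0)=1$, and let $\dot s_\alpha$ be the standard lift of $s_\alpha$. Then $\dot s_\alpha\lambda_0(-1)$ has order two, and $\rho(\lambda_0)=t_{\lambda_0}\dot s_\alpha\lambda_0(-1)$ has square $t_{2\lambda_0-\alpha^\vee}$, as required.

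The functor $\lambda\mapsto\delta_{\rho(\lambda)}$ is central, and in $\overline{\cH^M}$ it has the same values as $\Phi^M_{B\cap M}$ up to a shift by $\pm\alpha(\lambda)$. So $\cW_B$ is obtained from a monoidal functor which factors through $X_\ast/\bZ\alpha^\vee$ by shifts which are even on $\alpha^\vee$. Hence $c(\lambda,\alpha^\vee)=1$ for all $\lambda$. The simple coroots generate $\bZ\Phi_H^\vee$, so $c=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hecke}}\label{sec:formal}
The pairs $(C_s,\epsilon_s)$ have no automorphisms, and they are permuted by $\sigma$ and by $\widetilde\Omega$. Let $\Gamma$ be the semidirect product of the free monoid on $S$ with $\Omega$. By Proposition \ref{prop:omega} we get a $\sigma$-equivariant monoidal functor $\Gamma\to\cH$. Let $\mathcal C$ be the monoidal category with monoid of objects $\Gamma$ and with morphism complexes taken in $\cH$. Its idempotent-complete stable envelope is $\cH$.

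There are no morphisms between objects with different images in $\Omega$. So Proposition \ref{prop:neutral} describes the cohomology of $\mathcal C$, with its monoidal structure and the action of $\sigma$, in terms of the root datum of $H$. It remains to see that the cohomology determines $(\mathcal C,\sigma)$. This is the familiar principle that purity implies formality; compare \cite{Pe}.

Choose $N$ such that $\sigma^N$ acts trivially on $X_\ast$. Call a complex with an automorphism \emph{pure} if its cohomology is even and the automorphism acts on $H^{2i}$ by $q^{-Ni}$. Modules over $\Lambda[\bZ]$ on which the generator acts by different scalars have no derived morphisms. So a pure complex is the sum of its cohomology groups, and mapping spaces between pure complexes are discrete. Thus the pure complexes form an ordinary symmetric monoidal category, which cohomology identifies with that of evenly graded vector spaces.

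The morphism complexes of $\mathcal C$, with the automorphism $\sigma^N$, are pure. The composition, the monoidal structure and the automorphism $\sigma$ are given by $\sigma^N$-equivariant maps between their tensor products, together with higher homotopies among such maps. All these data are therefore determined by their effect on cohomology.

We obtain a $\sigma$-equivariant monoidal equivalence $\cH_H\cong\cH$ which preserves $R$, the $C_s$ and the $\nabla_\omega$. By \eqref{eq:triangles} it preserves the $\nabla_s$, and hence all $\nabla_w$. \qed

\section{Deligne--Lusztig sheaves and the trace of Frobenius}\label{sec:trace}

For $w\in\widetilde W_H$ consider the map
\[
p_w\colon Y_w=J_y\dot w\sigma(J_y)/\Ad_\sigma J_y\longrightarrow\Isoc_G.
\]
Its fibre over $b$ is $X_w(b)=\{gJ_y\colon g^{-1}b\sigma(g)\in J_y\dot w\sigma(J_y)\}$. As $\sigma$ fixes $\chi$, the equivariant local system on the double coset descends to a local system $\chi_w$ on $Y_w$. The map $p_w$ is a representable map of finite type to $LG/\Ad_\sigma I$, followed by an ind-proper map. So we may define
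\[
\DL_w=p_{w!}(\chi_w^{-1}\otimes\omega_{Y_w}),\qquad\Hom(\DL_w,\cF)=R\Gamma(Y_w,\chi_w\otimes p_w^!\cF),
\]
where $R\Gamma$ stands for $\Hom(\omega_{Y_w},-)$.

Let $\cP=D(LG/J_y,\chi)$ be the $LG$-module which corepresents $\cM\mapsto\cM^{J_y,\chi}$. By (A1) it has a dual $\cP^\vee$, with $\cP^\vee\otimes_A\cM=\cM^{J_y,\chi}$. Put $\widehat\cH=\End_A(\cP)$. By Theorem \ref{thm:mackey}, each bounded set contains only finitely many relevant orbits, and their stabilizers are extensions of $\bar T$ by connected pro-unipotent groups. So $\widehat\cH$ is an ordinary presentable category. It contains $\cH$, and it is compactly generated by the objects $\nabla_w\otimes_R\Lambda$ of $\cH$. Thus Theorem \ref{thm:hecke} gives
\begin{equation}\label{eq:big}
(\widehat\cH_H,\sigma)\cong(\widehat\cH,\sigma).
\end{equation}
Let $\Tr(\widehat\cH,\sigma)$ be the Hochschild homology of $\widehat\cH$ with coefficients in the $\sigma$-twisted regular bimodule.

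\begin{prop}\label{prop:trace}
The category $\Shv(\Isoc_G)_\chi$ is equivalent to the category of continuous functors from $\Tr(\widehat\cH,\sigma)$ to complexes of $\Lambda$-vector spaces. Up to shift, the functor attached to $\cF$ takes the value $\Hom(\DL_w,\cF)$ on $\nabla_w$. The categories attached to characters in different $W$-orbits are orthogonal.
\end{prop}

The space $LG/J_y$ is not ind-proper. The following lemma serves as a substitute. Let $V=D(I/J_y,\chi)$, so that $\cP=A\otimes_{D(I)}V$, and put $\fb=V\otimes_{\End_IV}V^\vee$.

\begin{lm}\label{lm:adjoint}
The evaluation map $\fb\to D(I)$ has a right adjoint as a map of $D(I)$-bimodules.
\end{lm}

\begin{proof}
Let $e\in D(I^+)$ be the idempotent of $(J_y^+,\chi)$. We use a theorem of Boyarchenko and Drinfeld \cite[Theorem 1.41]{BD}, applied to a unipotent quotient of $I^+$ of finite type. It says in particular the following: if a connected subgroup with a multiplicative local system has no relevant elements outside itself, then the average of its idempotent under conjugation is a closed idempotent. The hypothesis holds by Corollary \ref{cor:mackey}.

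In the Verdier dual form, we get a central idempotent coalgebra $\varepsilon$ for $\ast$-convolution. It is a shift of the integral of $\delta_g\ast e\ast\delta_{g^{-1}}$ over $g\in I^+/J_y^+$, and $\varepsilon\ast e\cong e$. It is $\bar T$-equivariant, hence central in $D(I)$. So $\varepsilon D(I)$ is a two-sided ideal whose inclusion has a right adjoint.

Now $D(I)e$ is a retract of $D(I)\varepsilon$. The integral formula shows that $D(I)\varepsilon$ is a retract of $D(I)e\otimes D(I^+/J_y^+)$. Finally $eD(I)e=D(\bar T)$ by Corollary \ref{cor:mackey}. Therefore
\[
\varepsilon D(I)=D(I)e\otimes_{D(\bar T)}eD(I).
\]
The map $\fb\to\varepsilon D(I)$ is obtained from the map in (A3) by tensoring with $D(I)e$ on the left and $eD(I)$ on the right. So it has a right adjoint, and we conclude by (A2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
For an $A$-bimodule $N$, let $Z(N)$ be the category of maps from the $\sigma$-twisted Hochschild homology of $N$ to $D(\mathrm{pt})$. This is a contravariant $2$-functor of $N$. The twisted cyclic bar construction of $LG$ is the action groupoid of $\Ad_\sigma$, so $Z(A)=\Shv(\Isoc_G)$.

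Put $\fa=\cP\otimes_{\widehat\cH}\cP^\vee$. By cyclic invariance of Hochschild homology, $Z(\fa)$ is the category of continuous functors on $\Tr(\widehat\cH,\sigma)$. Evaluation $\fa\to A$ induces a functor $\Pi\colon Z(A)\to Z(\fa)$. To compute $\Pi(\cF)$ on an object of $\cH\cong\cH_{y,\sigma(y)}$, one pulls this object back to $LG/\Ad_\sigma J_y$ and pairs it with $\cF$. On $\nabla_w$ this gives a shift of $\Hom(\DL_w,\cF)$. So the kernel of $\Pi$ is the right orthogonal of $\Shv(\Isoc_G)_\chi$. It remains to show that $\Pi$ has a fully faithful left adjoint, for its image is then $\Shv(\Isoc_G)_\chi$.

Consider the bimodule map
\[
m\colon N=A\otimes_{D(I)}\fb\otimes_{D(I)}A\longrightarrow D(LG\times^ILG)\longrightarrow A.
\]
The first arrow has a right adjoint by Lemma \ref{lm:adjoint}. The second has one because $LG/I$ is ind-proper. So $m$ has a right adjoint $m^R$ as a bimodule map.

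As a left module, $N$ is a colimit of objects $\cP\otimes\mathcal N$ with $\mathcal N\in\AG$, so that $\fa\otimes_AN=N$. Applying $\fa\otimes_A-$ to the pair $(m,m^R)$, we get an adjunction between $N$ and $\fa$ with the same monad $m^Rm$. Hence both $Z(A)\to Z(N)$ and $Z(\fa)\to Z(N)$ preserve colimits and have left adjoints, and they induce the same monad on $Z(N)$. The second functor is conservative, because $\cP\otimes\cP^\vee\to\fa$ factors through $N$. By the Barr--Beck--Lurie theorem, $Z(\fa)$ is the category of modules over this monad. The functor $\Pi$ is the comparison functor, and so it has a fully faithful left adjoint. Its image is generated by the image of $Z(m^R)$.

Finally let $\chi'$ lie in another $W$-orbit, with corresponding objects $\cP'$ and $\fa'$. By Theorem \ref{thm:mackey}, $\cP'^\vee\otimes_A\cP=0$, and so $\fa'\otimes_AN=0$. The composite $\fa'\to A\to N$ factors through $\fa'\otimes_AN$. So the image of $Z(m^R)$ lies in the kernel of $Z(A)\to Z(\fa')$, which is the asserted orthogonality.
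\end{proof}

In particular, up to shift, $\DL_w$ does not depend on the choice of $y\in\mathbf a$.

\section{Realization of the local Langlands correspondence}\label{sec:LLC}

We now prove Theorem A. Part (i) follows from \eqref{eq:big} and Proposition \ref{prop:trace}, applied to $(G,\chi)$ and to $(H,1)$. The assertion on $\DL_w$ holds because $E$ matches the functors corepresented by $\DL_w^H$ and $\DL_w$, up to shift.

\subsection{L-parameters}
Describe parameters as Weil--Deligne representations. A homomorphism from a finite group to $\hat G$ has no deformations other than conjugates. Hence $\Loc_{G,\chi}$ is the quotient by $\hat H$ of the scheme of pairs $(g,N)$ of the following kind. The element $g\in\hat G\sigma$ is the image of Frobenius and is compatible with $\hat\chi$, and $N\in\mathrm{Lie}\,\hat H$ satisfies the usual relation with $g$.

The elements $g$ compatible with $\hat\chi$ form a coset $\hat Hg_0$. As $\hat H$ is connected, we can choose $g_0$ to preserve a pinning of $\hat H$ with torus $\hat T$ and positive coroots $\Phi_H^+$. It then acts on $\hat H$ as the Frobenius of $H$. So $(hg_0,N)\mapsto(h\sigma,N)$ is an isomorphism
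\[
\Loc_{G,\chi}\cong\Loc_H^\unip.
\]
With (Z2), part (i) and the last assertion of Proposition \ref{prop:trace}, this proves part (ii).

\subsection{Newton strata}
For $w\in\widetilde W_H$ let $\nu_w$ be the Newton point of $w\sigma$, and let $V_w=\{x\in\mathscr A\colon w\sigma(x)=x+\nu_w\}$. A point of $V_w$ is \emph{regular} for $H$ if each root hyperplane of $H$ through it contains $V_w$. Call $w$ \emph{good} if the closure of $\mathbf a$ contains such a point.

By He--Nie \cite[\S2]{HN}, every $w$ can be transformed into a good element by $\sigma$-conjugations with simple reflections which do not increase the length. By the usual Deligne--Lusztig reduction, the $\DL_w^H$ with $w$ good therefore generate $\Shv(\Isoc_H)^\unip$. Each $b'\in B(H)$ is represented by a good $w$, and we send $b'$ to the class of $\dot w$ in $B(G)$. This is well defined, since both classes are determined by the Newton point and the Kottwitz invariant of $w$.

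\begin{lm}\label{lm:good}
Let $w$ be good, and let $b$ be the class of $\dot w$. Then $\DL_w=i_{b!}Q$, where $Q$ is a finite sum of shifts of finitely generated projective representations of $G_b(K)$.
\end{lm}

\begin{proof}
We follow the approximation argument of \cite{GHKR}. Let $x\in V_w$ be a regular point in the closure of $\mathbf a$. Moving it slightly in $V_w$, we may assume that it is regular for $G$ as well. Let $F=\Ad(\dot w)\sigma$, and let $L$ be the centralizer of $\nu_w$. The parahoric $G_x$ equals $L_xG_{x,0+}$, and $F(L_x)=L_x$. By Lang's theorem, each element of $G_x$ is $F$-conjugate under $L_x$ into $G_{x,0+}$.

For $t>0$, write an element of the Moy--Prasad group $G_{x,t}$ as $g^-g^0g^+$, according to the sign of the roots on $\nu_w$. Both $F(g^-)$ and $F^{-1}(g^+)$ lie in $G_{x,t+}$. So the element is $F$-conjugate under $G_{x,t}$ into $g^0G_{x,t+}$, and then into $G_{x,t+}$ by Lang's theorem. In the limit we see that $G_x\dot w\sigma(G_x)$ is a single $G_x$-orbit, over any algebraically closed field. By (Z1), its quotient by $G_x$ is the classifying stack of the compact open subgroup $G_x^F$ of $G_b(K)$.

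Choose $y$ close to $x$, so that $J_y\subseteq G_x$. Then $p_w$ factors through this classifying stack, with fibres of finite type. So $Q$ is compactly induced from a bounded complex of finite-dimensional smooth representations of $G_x^F$, and such a complex splits.
\end{proof}

The lemma applies equally to $H$. By (Z1) and (Z2), the unipotent sheaves extended by zero from $b'$ are generated by the $\DL_w^H$ with $w$ good of class $b'$. So $E$ takes them to sheaves extended by zero from $b$.

If $b'<b''$ in $B(H)$, their Newton points have different norms, and so their images in $B(G)$ differ. Thus the classes over a given $b$ are pairwise incomparable, and sheaves extended by zero from them are orthogonal. We get a fully faithful functor
\[
E_b\colon\prod_{b'\mapsto b}D(\mathrm{Rep}\,H_{b'}(K))^\unip\longrightarrow D(\mathrm{Rep}\,G_b(K)),
\]
whose image is generated by the objects $i_b^\ast\DL_w$.

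By Lemma \ref{lm:good}, after passing to direct summands, we find finitely generated projective generators $P_j$ of the source such that $E_b(P_j)=Q_j[d_j]$ with $Q_j$ projective. Both $R\Hom(P_i,P_j)$ and $R\Hom(Q_i,Q_j)$ lie in degree zero. So they vanish unless $d_i=d_j$, and $P_j\mapsto Q_j$ is an equivalence of additive categories. The series $\mathscr E(G_b,\chi)$ is the set of irreducible quotients of the $Q_j$. It is in bijection with the set of simple modules over this additive category, and so is the set of irreducible quotients of the $P_j$. This proves part (iii) and completes the proof of Theorem A. \qed

\subsection{Cuspidality}

\begin{cor}\label{cor:regular}
Suppose that $\chi$ has trivial stabilizer in $W$ and that $T$ is elliptic. Then every object of $\Shv(\Isoc_G)_\chi$ has zero stalk and costalk at each non-basic $b$. For basic $b$, the series $\mathscr E(G_b,\chi)$ consists of supercuspidal representations. They are indexed by the pairs of a class in $B(T)$ over $b$ and an unramified character of $T(K)$.
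\end{cor}

\begin{proof}
Here $H=T$, and all $\nu_w$ are central. So the category is generated by sheaves on the basic strata, which are closed. The indexing is Theorem A(iii). We may take $P_j=\cind_{T(\cO_K)}^{T(K)}\Lambda$, so that $\End(Q_j)=\Lambda[X_\ast^\sigma]$. The Krull dimension of this ring is the split rank of the centre of $G$. The centre of each Bernstein block met by $Q_j$ acts faithfully on the corresponding summand, whose endomorphism ring is finite over it. So this block has the same dimension, and it is supercuspidal.
\end{proof}

\section{Disconnected centralizers and Hecke operators}\label{sec:conj}

Sections \ref{sec:types} and \ref{sec:mackey} do not use the connectedness of $\hat H$. In general one can define $\DL_w$ for all $w\in X_\ast\rtimes W$ fixing $\chi$. The group $\Omega$ is then replaced by an extension of $\pi_0(\hat H)$ by $X_\ast/\bZ\Phi_H^\vee$, and we expect $\widetilde\Omega$ to record the extension class of $\hat H$. The comparison \cite{GHILZ} between sheaves on $\Isoc_G$ and on $\mathrm{Bun}_G$ suggests the following, which we do not prove.

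\begin{conj}
For every $\chi$, the category $\Shv(\Isoc_G)_\chi$ is a direct factor of $\Shv(\Isoc_G)$ and is equivalent to $\IndCoh(\Loc_{G,\chi})$. The equivalence can be chosen compatibly with the spectral action of \cite{FS}.
\end{conj}

\end{document}
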